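# Nonconvex matrix completion at the optimal sampling rate, for every condition number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a nonconvex algorithm that recovers a μ-incoherent n×n matrix of rank r from O(μnr log n) random entries. This matches the information-theoretic lower bound. The sample size depends on neither the condition number nor the accuracy, and every iteration reuses the same sample. The algorithm combines smooth singular value thresholding with tangent-space least squares. It reaches accuracy ε in O(r(log n + log log(1/ε))) rounds, and a first-order version runs in time Õ(μnr² log(1/ε)). With noise, the error is proportional to the noise level, with no assumption on the singular values.

## 1. Introduction

Let $M\in\mathbb R^{n_1\times n_2}$ have singular values $\sigma_1\ge\dots\ge\sigma_r>\sigma_{r+1}=0$. Put $n=n_1+n_2$ and $\kappa=\sigma_1/\sigma_r$. We assume that $M$ is *μ-incoherent*: the rows of its left and right singular vector matrices have squared norms at most $\mu r/n_1$ and $\mu r/n_2$. Each entry belongs to the observed set $\Omega$ independently with probability $p$.

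### Previous results

In the square case with $\mu r\log n=o(n)$, every method needs order $\mu nr\log n$ entries (Candès–Tao [4]; see also [8]). Nuclear norm minimization was recently shown to attain this bound, by Hariri [8] and in [1], improving on Ding–Chen [7]. These results concern a semidefinite program and do not give a nearly linear-time algorithm. For fast algorithms a gap has remained.

| Method | Sample size | Nearly linear time |
|---|---|---|
| Nuclear norm [1, 8] | $\mu nr\log n$ | not provided |
| Jain–Netrapalli [9] (bounded μ) | $nr^5\log^3n$ | yes |
| Kelner et al. [10] (bounded μ, up to logarithms) | $nr^{2+o(1)}$ | yes |
| Cai–Lu–You [2] | $\mu nr\log n\,\log(2\mu r\kappa)$ | yes |
| **This paper** | $\mu nr\log n$ | yes |

To our knowledge, [2] is the best previous nonconvex guarantee that is linear in $r$. Its initialization uses an independent batch of samples at each scale. This costs the factor $\log(2\mu r\kappa)$, which is at least of order $\log n$ when $r$ is a power of $n$, and is unbounded in $\kappa$. We remove it.

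### The algorithm

Let $P_\Omega$ set unobserved entries to zero, and put $\|Z\|_\Omega=p^{-1/2}\|P_\Omega Z\|_F$. The operator norm is $\|\cdot\|$. Let $T_X$ be the tangent space at $X$ to the matrices of the same rank. Let $\lceil a\rceil_2$ be the least integer power of two that is at least $a$, with $\lceil0\rceil_2=0$. Define

$$f(x)=x\exp\big(-(|x|-1)^{-4}\big)\quad(|x|>1),\qquad f(x)=0\quad(|x|\le1).$$

The matrix $f_\lambda(G)$ is obtained by replacing each singular value $s$ of $G$ by $\lambda f(s/\lambda)$.

Start from $X=0$ and $\lambda=\lceil n^{11}\|M\|_\Omega\rceil_2$. While $\lambda>0$, repeat the following round.

1. **Thresholding.** Set $X\leftarrow f_\lambda(X+p^{-1}P_\Omega(M-X))$, and then $\lambda\leftarrow\lambda/2$.
2. **Tangent step.** Let $k=\operatorname{rank}X$. If $k\ge1$ and $\sigma_k(X)\ge n^3\lambda$, let $X'$ be a best rank-$k$ approximation of $\arg\min_{Z\in T_X}\|Z-M\|_\Omega$, and put $\lambda'=\lceil n^{11}\|X'-M\|_\Omega\rceil_2$. If $\lambda'<\lambda$, replace $(X,\lambda)$ by $(X',\lambda')$.

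The only inputs are $p$ and the observations.

**Theorem 1.** There is an absolute constant $C_0$ such that, if
$$p\ge C_0\,\frac{\mu r\log n}{\min(n_1,n_2)},$$
then the following hold with probability at least $1-n^{-10}$.

**(a)** After every round, $\operatorname{rank}X\le r$ and $\|X-M\|\le5\lambda$.

**(b)** For every $\varepsilon\in(0,1/4)$, the number of rounds until $\lambda\le\varepsilon\|M\|$ is
$$O\Big(\min\Big\{\log\tfrac n\varepsilon,\ \ \log(n\kappa)+\log\log\tfrac1\varepsilon,\ \ r\big(\log n+\log\log\tfrac1\varepsilon\big)\Big\}\Big).$$

**(c)** Given $r$ and $\varepsilon$, a randomized implementation of Step 1 alone achieves $\|X-M\|\le\varepsilon\|M\|$ in $T=O(\log(n/\varepsilon))$ rounds. Each round costs $O((|\Omega|r+nr^2)\log(nT))$ operations.

We count real arithmetic operations and charge $O(nr^2)$ for the SVD of an $r\times n$ matrix. Constants and powers of $n$ are not optimized.

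**Theorem 2.** Let $p$ be as in Theorem 1, and suppose we observe $M+\zeta$ on $\Omega$. Assume the $\zeta_{ij}$ are i.i.d., symmetric and independent of $\Omega$, with $\mathbb E|\zeta_{ij}|^k\le k!\,\sigma^k$ for all $k$ and some $\sigma>0$. Run Step 1 alone on these data, from $X=0$ and any power of two $\lambda\ge n^{20}(\|M\|+\sigma)$. Stop at $\lambda_*=\lceil6\sigma\sqrt{C_0n\log n/p}\,\rceil_2$. With probability at least $1-n^{-10}$,
$$\operatorname{rank}X\le r,\qquad\|X-M\|\le5\lambda_*=O\big(\sigma\sqrt{n\log n/p}\big).$$

For comparison, the noise-proportional bounds of Chen et al. [5] avoid the factor $\sqrt{\log n}$. They require order $\kappa^4\mu^2r^2n\log^3n$ samples and a lower bound on $\sigma_r/\sigma$.

### Ideas and credit

Step 2 is the iteration that Wu, Cai, Xu and Yang [13] use for spectral compressed sensing. It is a Riemannian Gauss–Newton step (see also [2, 11]). Their analysis needs a near-isometry on the current tangent space, and gives a recursion of the form $e^+\lesssim e^2/\sigma_{\min}+\text{noise}$. We apply it at every intermediate rank, treating the undiscovered part of $M$ as the noise. This crosses each large spectral gap in doubly logarithmic time. The same near-isometry, applied between consecutive tangent spaces, makes Step 1 stable.

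Step 1 is related to the stagewise methods of [2, 9]. The difficulty is that its iterates depend on $\Omega$. We approximate them by polynomials of degree $\lceil\log n\rceil$ in the sampling variables and bound these by trace moments. This builds on Hariri's treatment [8] of the linear dual certificate. The cycle estimate, the use of cumulants and the choice of moment order below all appear there.

A map that produces low rank must vanish on an interval, so it is not analytic, and its Taylor coefficients grow faster than geometrically. Our new moment bound covers nonlinear expressions and gains a factor $(\log n)^{-1/2}$ for each connected component of a diagram. This gain pays for the growth.

## 2. Preliminaries

The symbols $C,c$ denote absolute constants that do not depend on $\eta$ or $C_0$. We first fix a small absolute $\eta>0$ and then take $C_0$ large. Put $L=\lceil\log n\rceil$ and $\nu=p/(C_0\log n)$. Then

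$$\frac1n\le\frac{\mu r}{\min(n_1,n_2)}\le\nu\le\frac1L,\qquad\frac{\nu L}p\le\frac2{C_0},\qquad\frac1p\le\frac n{C_0}.\tag{1}$$

In particular $n\ge C_0$ is large.

In Sections 2–5 we identify a rectangular matrix $Z$ with its symmetric dilation $\begin{pmatrix}0&Z\\Z^T&0\end{pmatrix}$. This preserves operator norms and multiplies Frobenius norms by $\sqrt2$. Since $f$ is odd, $f_\lambda(G)$ becomes $\lambda f(G/\lambda)$.

Let $U\in\mathbb R^{n\times2r}$ be the block diagonal matrix formed from the left and right singular vectors of $M$, and let $P=UU^T$. The rows of $U$ have squared norm at most $\nu$.

Let $\omega_{ij}$ be the sampling indicators. Let $W$ be the dilation of $(\omega_{ij}/p-1)$, and write $H(Z)=W\circ Z$ for the entrywise product. Then
$$X+p^{-1}P_\Omega(M-X)=M+H(M-X),\qquad\|H(Z)\|_F\le p^{-1}\|Z\|_F.$$

Let $D_j$ be the diagonal 0/1 matrix marking the observed positions in column $j$ of the dilation. For $n\times n$ matrices set $\|Z\|_\Omega^2=p^{-1}\sum_j\|D_jZe_j\|^2$.

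For Theorem 2 only, let $W'$ be the dilation of $(\omega_{ij}\zeta'_{ij}/p)$. Here the $\zeta'_{ij}$ are i.i.d., centered and independent of $\Omega$, with $\mathbb E|\zeta'_{ij}|^k\le k!$.

Put $g(x)=x-f(x)$. We have $|g(x)|\le|x|$, and $|g(x)|\le|x|(|x|-1)^{-4}$ for $|x|>1$. Hence $|g|\le2$. Write $y=y(z)=\min(1,|\operatorname{Im}z|)$.

**Lemma 3.** There is a complex measure $\rho$ on $\{|z|\ge1\}\setminus\mathbb R$ such that
$$g(x)=\int\frac{d\rho(z)}{z-x}\quad(x\in\mathbb R),\qquad\int y^{-a}\,d|\rho|\le C^aa^{a/4}\quad(a\ge1).$$

*Proof.* Let $\mathcal S=\{1+se^{i\theta}:s>0,\ |\theta|<\pi/12\}$. Put $F(z)=z\exp(-(z-1)^{-4})$ on $\mathcal S$, and extend $F$ oddly to $-\mathcal S$. On $\overline{\mathcal S}$,
$$|F(z)|\le|z|e^{-1/(2s^4)},\qquad|z-F(z)|\le|z|s^{-4}.$$

Apply Cauchy's formula to $z-F(z)$ on each of $\pm\mathcal S$, and to $z$ on the disc $|z|<2$ with both closed sectors removed. The sum of the three formulas represents $g(x)$ for real $x\ne\pm1$.

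On the four boundary segments inside the disc, the terms $z$ cancel. The remaining density is $O(e^{-1/(2s^4)})$, and $y\ge cs$ there. On the rest of the contour, $y\ge c$ and the density is integrable. The moment bound follows from $\sup_ss^{-a}e^{-1/(2s^4)}\le a^{a/4}$. The points $x=\pm1$ follow by continuity. ∎

The resolvent identity now gives, for real symmetric $B$ and $\Delta$,
$$\|Df(B)\Delta\|_F\le C\|\Delta\|_F,\qquad\|f(B+\Delta)-f(B)-Df(B)\Delta\|_F\le C\|\Delta\|_F^2.\tag{2}$$

## 3. A moment bound for nonlinear expressions

A *letter* is a deterministic $n\times n$ matrix $FBF^T$, where $B$ is complex with $\|B\|\le1$, and $F$ is real with orthonormal columns and squared row norms at most $\nu$. For example, $P$ is a letter.

A *diagram* consists of:

- a directed cycle of *solid* edges, each carrying a letter;
- possibly one further vertex, the *apex*, with a prescribed label in $[n]$;
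- *dashed* edges, each carrying $W$ or $W'$, which form a forest after at most one of them is deleted.

Its *value* is the sum, over all labelings of the cycle vertices by $[n]$, of the product of the matrix entries on all edges.

**Lemma 4.** Suppose a diagram has $m\le12L$ dashed edges, and $h$ components of its dashed graph contain an edge. Then
$$|\mathbb E\,\mathrm{value}|\le n^3\big(C\sqrt{\nu L/p}\big)^mL^{-h/2}.$$

*Proof.* **A deterministic estimate** (cf. [8]). Consider a closed walk $x_1,\dots,x_\ell$ with $u$ distinct vertices, whose $k$-th edge carries the letter $F_kB_kF_k^T$. Allow each vertex a label-dependent weight of modulus at most one. We claim that the sum over labelings has modulus at most
$$n\nu^{\ell-u}.\tag{3}$$

Put $A_{k,i}=F_{k-1}^Te_ie_i^TF_k$, with $F_0=F_\ell$, and absorb each weight into the first visit to its vertex. The sum equals $\sum_\phi\operatorname{tr}\prod_kA_{k,\phi(x_k)}B_k$.

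For a vertex visited once, summing over its label gives $\sum_iA_{k,i}$, which has norm at most 1. Give every other vertex its own tensor factor. At its first, intermediate and last visits use, respectively,
$$\sum_iA_{k,i}\otimes e_i^T,\qquad\sum_iA_{k,i}\otimes e_ie_i^T,\qquad\sum_iA_{k,i}\otimes e_i.$$
Multiplying these operators forces equal labels at all visits to the vertex. Their norms are at most $\sqrt\nu$, $\nu$ and $\sqrt\nu$. A vertex visited $j$ times therefore costs $\nu^{j-1}$, and the trace costs $n$. This proves (3).

**Cumulants.** Extend the pairs $(\xi_{ij},\xi'_{ij})=(\omega_{ij}/p-1,\ \omega_{ij}\zeta'_{ij}/p)$ to an i.i.d. family indexed by $[n]^2$. If $a,b$ are the indicators of the two sides of the dilation, then $W_{ij}=a_ib_j\xi_{ij}+a_jb_i\xi_{ji}$, and likewise for $W'$. At the cost of a factor $2^m$, we may thus assume that the dashed edges are directed and carry $\xi$ or $\xi'$, with 0/1 weights on the vertices.

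For $|z_1|,|z_2|\le1/8$ we have $|\log\mathbb Ee^{z_1\omega+z_2\omega\zeta'}|\le p$. By Cauchy's estimate, every joint cumulant of $\xi,\xi'$ of order $k\ge2$ is at most $16^k(k-1)!\,p^{1-k}$ in modulus. Those of order one vanish.

The moment–cumulant formula gives a sum over partitions $\pi$ of the dashed edges into blocks of size at least two. For each $\pi$, we identify the tails within each block, and also the heads, and then sum freely over the labels.

Let $v,v'$ be the numbers of vertices before and after this identification. Let $\gamma,\gamma'$ be the numbers of dashed components, including isolated vertices. The forest hypothesis gives $v\ge m+\gamma-1$. Also $v'\le|\pi|+\gamma'$, since each block becomes one edge.

The solid cycle becomes a closed walk with $\ell-u\ge v-v'-1$, where the $-1$ allows for the apex. By (3) and (1), the sum over labels is at most
$$n\nu^{m-|\pi|+\gamma-\gamma'-2}\le n^3\nu^{m-|\pi|}L^{-(\gamma-\gamma')}.$$
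Consequently
$$|\mathbb E\,\mathrm{value}|\le n^3\,32^m\sum_\pi L^{-(\gamma-\gamma')}\prod_{B\in\pi}(|B|-1)!\,(\nu/p)^{|B|-1}.\tag{4}$$

**The gain from components.** Put $\alpha=12L\nu/p\le1$. Let $s(k)$ be the sum of the products in (4) over singleton-free partitions of a $k$-set. Thus $s(0)=1$ and $s(1)=0$. The number of permutations of $k$ points with $j$ cycles is at most $\binom kjk^{k-j}$. So for $2\le k\le12L$,
$$s(k)\le\sum_{j\le k/2}\binom kj(k\nu/p)^{k-j}\le2^k\alpha^{k/2}\Big(\frac k{12L}\Big)^{k/2}\le\frac{4^k\alpha^{k/2}}L.\tag{5}$$

Call one of the $h$ components *closed* if its edge set is a union of blocks of $\pi$. Suppose exactly $j$ components are closed. Each of the others merges with another component, so $\gamma-\gamma'\ge(h-j)/2$.

Fix the set of closed components. Apply (5) to each of them, and use $s(k)\le4^k\alpha^{k/2}$ for the remaining edges. The corresponding part of the sum in (4) is at most
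$$4^m\alpha^{m/2}L^{-j-(h-j)/2}\le4^m\alpha^{m/2}L^{-h/2}.$$
There are at most $2^m$ choices for the set of closed components. ∎

We now define, recursively, the expressions that occur in the iteration.

- A *word* is a nonempty formal product of letters and random factors.
- A *random factor* is $W\circ v$ or $W'\circ v$, where $v$ is a word with at least one letter in its top-level product.
- A *chain* is a product of random factors only.

The *degree* of a word is its number of occurrences of $W$ and $W'$. An *enclosed run* is a maximal nonempty string of consecutive random factors with a letter on each side, within one product. Let $h(w)$ count the enclosed runs of $w$ at all levels of nesting. Define the norm
$$\|Z\|_\sharp=\max\Big\{\|Z\|,\ \ L^{1/4}\|ZU\|,\ \ p^{-1/2}\max_j\|D_jZU\|\Big\}.$$

**Lemma 5.** Let $w$ be a chain of degree $d\le L$, and put $q=2\lceil L/d\rceil$. Then
$$(\mathbb E\|w\|_\sharp^q)^{1/q}\le\delta^dL^{-h(w)/2},\qquad\text{where }\delta=C\sqrt{\nu L/p}.$$

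*Proof.* Represent each word by a graph with two terminals, corresponding to its row and column indices. A letter is a solid edge. A product is a series composition. The operation $W\circ v$ or $W'\circ v$ adds a dashed edge between the terminals of $v$. Induction gives three facts.

- The solid edges form a path through all vertices.
- The dashed edges form a forest. If the top-level product contains a letter, the terminals lie in different dashed components, so joining them creates no cycle.
- Each enclosed run gives its own dashed component, which contains an edge and neither terminal.

Write $h=h(w)$. Then $\operatorname{tr}(w^*w)^{q/2}$ is the value of a diagram with $qd$ dashed edges and at least $qh$ nontrivial components. The same holds for $\operatorname{tr}(Pw^*w)^{q/2}$, with $q/2$ additional components. These traces dominate $\|w\|^q$ and $\|wU\|^q$.

Next, $p^{-1}D_j\preceq I+\operatorname{diag}(We_j)$. Hence
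$$p^{-1}\|D_jwU\|^2\le\|w\|^2+\|Z_j\|,\qquad Z_j=U^Tw^*\operatorname{diag}(We_j)\,wU.$$
The matrix $Z_j$ is Hermitian and $q$ is even, so
$$\|Z_j\|^q\le\operatorname{tr}\big(Pw^*\operatorname{diag}(We_j)w\big)^q.$$
This trace is the value of a diagram whose apex has label $j$. The apex is joined to $q$ vertices in different dashed components, so the dashed graph is a forest. It has $q(2d+1)$ edges and at least $2qh$ nontrivial components.

Since $2L\le qd\le4L$, Lemma 4 applies to all three traces. Sum over $j$ and take roots. The powers of $n$ are absorbed into $\delta^d$ because $n^{1/q}\le e^{d/2}$. ∎

## 4. Polynomial reference trajectories

For $t\in\mathbb Z$ put
$$\lambda_t=2^{-t},\qquad M_t=M/\lambda_t,\qquad\Psi_t(N)=M_t-f(M_t+N).$$
Suppose Step 1 is applied repeatedly, and $X_t$ is the iterate at threshold $\lambda_t$. Then $N_t=H(M-X_t)/\lambda_t$ satisfies
$$M-X_{t+1}=\lambda_t\Psi_t(N_t),\qquad N_{t+1}=2H(\Psi_t(N_t)).\tag{6}$$
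For real symmetric $N$ with $\|N\|\le1$ we have $g(N)=N$, and therefore
$$\Psi_t(N)=\int\big[(z-M_t-N)^{-1}-(z-N)^{-1}\big]\,d\rho(z).\tag{7}$$

For each starting index $s\in\mathbb Z$, define polynomials in an auxiliary variable $\tau$ by
$$N^s_s(\tau)=0,\qquad N^s_{t+1}(\tau)=2\tau H\big([\Psi_t(N^s_t(\tau))]_{<L}\big).\tag{8}$$
Here $[\cdot]_{<L}$ is the Taylor polynomial of degree $L-1$ at $\tau=0$. The polynomials $N^s_t$ have degree at most $L$, no constant term, and real symmetric coefficients.

By induction on $d$, the coefficient $[\tau^d]N^s_t$ is the same for all $s\le t-d$. For each $t$ it therefore suffices to consider $t-L\le s<t$.

**Lemma 6.** With probability at least $1-n^{-11}$, both of the following hold:
$$\big\|[\tau^d]\,N^s_t(\tau)^k\big\|_\sharp\le\eta^d\qquad\text{for all }s\le t\text{ and }1\le k\le d\le L,\tag{9}$$
$$\big|\|Z\|_\Omega^2-\|Z\|_F^2\big|\le\eta\|Z\|_F^2\qquad\text{for all }Z\in T_M.\tag{10}$$

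*Proof.* Statement (10) is the standard tangent-space estimate [3, 6]. The projection of a matrix unit onto $T_M$ has squared norm at most $2\nu$. The matrix Bernstein inequality therefore bounds the failure probability by $2n^2e^{-c\eta^2p/\nu}\le n^{-12}$.

For (9), call $\int w\,d\pi(w)$ a *mixture* if $\pi$ is a deterministic finite complex measure on words. Its *cost* is $\int L^{-h(w)/2}d|\pi|$. We show inductively that $[\tau^d]N^s_u$ is a mixture of random factors of degree $d$. Denote its cost by $c_{u,d}$, and put $c_u(x)=\sum_dc_{u,d}x^d$.

Write $R=(z-M_u)^{-1}=z^{-1}I+K$. Then $K=PKP$ and $\|K\|\le2/y$, so $yK/2$ is a letter. Also $g(M_u)$ is $2\theta_u$ times a letter, where $\theta_u=\|g(M_u)\|/2\le1$. By (7), with $N=N^s_u(\tau)$,
$$\Psi_u(N)=g(M_u)+\sum_{k=1}^{L-1}\int\big[R(NR)^k-z^{-k-1}N^k\big]d\rho+O(\tau^L).$$
Lemma 3 justifies expanding under the integral.

Substitute $R=z^{-1}I+K$. The term with no $K$ cancels, so every resulting word has a top-level letter. Applying $H$ to it gives a random factor, as the induction requires.

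A term with $a$ copies of $K$ creates $a-1$ enclosed runs. Since $|z|\ge1$, the terms of order $k$ multiply the product of the costs of their $k$ inputs by at most
$$\sum_{a=1}^{k+1}\binom{k+1}a(2C)^aa^{a/4}L^{-(a-1)/2}\le A^k.$$
Here $A\ge1$ is an absolute constant, because $a\le L$. Thus, for $x>0$,
$$c_{u+1}(x)\le2x\Big(2\theta_u+\sum_{k\ge1}(Ac_u(x))^k\Big).$$

Fix $t-L\le s<t$. Put $\Theta_t=\max_{t-L\le u<t}\theta_u$ and $x_0=1/(14A)$. If $s\le u<t$ and $c_u(x_0)\le\Theta_t/(2A)$, then
$$c_{u+1}(x_0)\le6x_0\Theta_t\le\Theta_t/(2A).\tag{11}$$
Since $c_s=0$, we get $c_t(x_0)\le\Theta_t\le1$. Hence $[\tau^d]N^s_t(\tau)^k$ is a mixture of chains of degree $d$ with cost at most $\Theta_tx_0^{-d}$.

Take $C_0$ so large that $\delta\le e^{-10}x_0\eta$. By Lemma 5 and the inequalities of Minkowski and Markov, this instance of (9) fails with probability at most
$$\Theta_t^q\,e^{-10dq}\le\Theta_t\,n^{-20}.$$

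The decay of $g$ at zero and infinity gives $\sum_{u\in\mathbb Z}|g(2^u\sigma_i)|\le C$ for each $i$. So $\sum_u\theta_u\le Cr$ and $\sum_t\Theta_t\le CLr$. The union bound over all $t,s,k,d$ is at most $CL^4rn^{-20}\le n^{-12}$. ∎

The summability of $\Theta_t$ is what lets one event cover infinitely many scales. From now on we work on this event.

## 5. The iterates follow the reference trajectories

Fix $s$ and write $\tilde N_t=N^s_t(1)$. By (9), $\|\tilde N_t\|\le2\eta$. We first show that $\tilde N_t$ almost solves (6).

**Lemma 7.** $\|\tilde N_{t+1}-2H(\Psi_t(\tilde N_t))\|_F\le2n^{-10}/p$.

*Proof.* Write $N(\tau)=N^s_t(\tau)$, and let $\Phi_z(\tau)$ be the integrand of (7) at $N(\tau)$. For complex $|\tau|\le1/(2\eta)$, (9) gives
$$\|N(\tau)\|\le2\eta|\tau|,\qquad\|N(\tau)P\|\le2\eta|\tau|L^{-1/4}.$$
Put $\varrho=\min(1,L^{1/4}y)/(12\eta)$. For $|\tau|\le\varrho$,
$$\|N(\tau)(z-M_t)^{-1}\|\le\|N(\tau)\|+(2/y)\|N(\tau)P\|\le1/2.$$
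So $\Phi_z$ is holomorphic and bounded by $4/y$ on this disc. Its $d$-th Taylor coefficient has norm at most $4y^{-1}\varrho^{-d}$. Also $\|\Phi_z(1)\|\le2/y$, because $N(1)$ is real symmetric. It follows that
$$\big\|\Phi_z(1)-[\Phi_z]_{<L}(1)\big\|\le4(L+1)\,y^{-1}(2/\varrho)^L.$$
Indeed, if $\varrho\ge2$ we sum the tail of the series. If $\varrho<2$ we bound the $L+1$ terms separately.

By Lemma 3, the integral of this bound against $|\rho|$ is at most
$$4(L+1)(24\eta)^L\int\big(y^{-1}+L^{-L/4}y^{-L-1}\big)d|\rho|\le(C\eta)^L\le n^{-11},$$
provided $\eta$ is small. Pass to the Frobenius norm and apply $2H$. ∎

Let the columns of $V_t$ be orthonormal eigenvectors of $M_t+\tilde N_t$ for the eigenvalues outside $[-1,1]$. On symmetric matrices define the tangent projection
$$\Pi_tZ=Z-(I-V_tV_t^T)Z(I-V_tV_t^T).$$

**Lemma 8.** For all $t,t'\ge s$, we have $\|\Pi_{t'}H\Pi_t\|_{F\to F}\le C\eta$.

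*Proof.* Write $V=V_t$, $N=\tilde N_t$ and $(M_t+N)V=V\Lambda$, so that $\|\Lambda^{-1}\|\le1$. Then $V-NV\Lambda^{-1}=M_tV\Lambda^{-1}=UQ$ for some $Q$ with $\|Q\|\le2$. Iterating gives
$$V=UQ+B,\qquad B=\sum_{k\ge1}N^kUQ\Lambda^{-k},\qquad\|B\|\le C\eta.$$

Expand each $N^k$ by degree. For degrees up to $L$ use (9). For $d>L$ use $p^{-1/2}\le\sqrt n$, the operator norm bounds on the coefficients of $N^s_t$, and the fact that $d$ has fewer than $2^d$ compositions. For every $j$ this gives
$$p^{-1/2}\|D_jB\|\le2\sum_{d\le L}d\eta^d+2\sqrt n\sum_{d>L}(2\eta)^d\le C\eta.\tag{12}$$

Let $Z=\Pi_tZ$ with $\|Z\|_F=1$. Then $Z=VY^T+YV^T$, where $Y=(I-\tfrac12VV^T)ZV$ and $\|Y\|_F\le1$. Split $Z=Z_0+Z_1$ with $Z_1=BY^T+YB^T$. Applying (12) to each column of $BY^T$ gives
$$\|Z_1\|_F+\|Z_1\|_\Omega\le C\eta.$$
The off-diagonal block of $Z_0=UQY^T+YQ^TU^T$ lies in $T_M$, and $\|Z_0\|_F\le2$. So $\|Z_0\|_\Omega\le3$ by (10).

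Split a unit matrix $Z'=\Pi_{t'}Z'$ in the same way. By (10), $|\langle Z_0',HZ_0\rangle|\le4\eta$. The other three terms of $\langle Z',HZ\rangle$ are $O(\eta)$, because
$$|\langle E',HE\rangle|\le\|E'\|_\Omega\|E\|_\Omega+\|E'\|_F\|E\|_F$$
for all $E,E'$. ∎

**Proposition 9.** Let $s\in\mathbb Z$, and let $X_s$ be any $n_1\times n_2$ matrix with $\|X_s-M\|_F\le n^{-10}\lambda_s$. For $t\ge s$ put $G_t=X_t+p^{-1}P_\Omega(M-X_t)$, and suppose that
$$\|X_{t+1}-f_{\lambda_t}(G_t)\|_F\le n^{-10}\lambda_t.$$
Then, for all $t\ge s$,
$$\|G_t-M\|\le\lambda_t/4,\qquad\operatorname{rank}f_{\lambda_t}(G_t)\le r,\qquad\|X_{t+1}-M\|\le5\lambda_{t+1}.$$
The index $s$, the matrix $X_s$ and the errors may all depend on $\Omega$.

*Proof.* Put $N_t=(G_t-M)/\lambda_t$, $\Delta_t=N_t-\tilde N_t$ and $J_t=Df(M_t+\tilde N_t)$. In an eigenbasis of $M_t+\tilde N_t$, the map $J_t$ multiplies entries by divided differences of $f$. These vanish when both eigenvalues lie in $[-1,1]$. Hence $J_t=\Pi_tJ_t\Pi_t$.

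Use (6), allowing for the error in each step, together with (2), Lemma 7 and (1). This gives
$$\Delta_{t+1}=-2H\Pi_tJ_t\Pi_t\Delta_t+R_t,\qquad\|R_t\|_F\le n\big(\|\Delta_t\|_F^2+n^{-10}\big).$$

We claim that $\|\Pi_t\Delta_t\|_F\le4n^{-9}$ and $\|\Delta_t\|_F\le n^{-7}$. Both hold at $t=s$, since $\|\Delta_s\|_F\le n^{-9}$. If they hold at $t$, then $\|R_t\|_F\le2n^{-9}$. By Lemma 8 and (2),
$$\|\Pi_{t+1}\Delta_{t+1}\|_F\le C\eta\cdot4n^{-9}+2n^{-9}\le4n^{-9},$$
$$\|\Delta_{t+1}\|_F\le(C/p)\cdot4n^{-9}+2n^{-9}\le n^{-7}.$$
This proves the claim.

Thus $\|N_t\|\le2\eta+n^{-7}\le1/4$. The rank bound follows from Weyl's inequality. Finally,
$$\|\Psi_t(N_t)\|=\|g(M_t+N_t)-N_t\|\le9/4,$$
which gives the error bound. ∎

## 6. The tangent step and the proof of Theorem 1

We return to rectangular matrices. We use two standard inequalities [12]: if $X$ and $Y$ both have rank $k$, then
$$\|P_{T_X}-P_{T_Y}\|\le\frac{2\|X-Y\|_F}{\sigma_k(Y)},\qquad\|(I-P_{T_X})Y\|_F\le\frac{\|X-Y\|_F^2}{\sigma_k(Y)}.\tag{13}$$
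Let $M^{(k)}$ be a rank-$k$ truncated SVD of $M$, and put $b_k=\|M-M^{(k)}\|_F\le\sqrt n\,\sigma_{k+1}$. The next lemma adapts the local analysis of [13].

**Lemma 10.** Let $X$ have rank $k$ with $1\le k\le r$, and suppose $e:=\|X-M\|_F\le\sigma_k/n$. Then
$$\tfrac12\|Z\|_F\le\|Z\|_\Omega\le2\|Z\|_F\qquad\text{for all }Z\in T_X\text{ and for }Z=X-M.\tag{14}$$
The least-squares problem in Step 2 has a unique solution, and
$$\|X'-M\|_F\le\sqrt n\,(b_k+e^2/\sigma_k).\tag{15}$$

*Proof.* By Eckart–Young, $b_k\le e$, so $\|X-M^{(k)}\|_F\le2e$. Since $T_{M^{(k)}}\subseteq T_M$, (13) shows that each $Z\in T_X$ is within $4\|Z\|_F/n$ of $T_M$. Also
$$X-M=P_{T_X}(X-M^{(k)})-(I-P_{T_X})M^{(k)}-(M-M^{(k)})$$
is within $12e/n$ of $T_M$. Now (14) follows from (10) and $\|\cdot\|_\Omega\le\sqrt n\|\cdot\|_F$. It implies that the least-squares solution $Z$ is unique.

Put $E=(I-P_{T_X})M$. By (13), $\|E\|_F\le b_k+4e^2/\sigma_k$. The matrix $Z-P_{T_X}M$ is the projection of $E$ onto $T_X$ in the seminorm $\|\cdot\|_\Omega$. By (14), its Frobenius norm is at most $2p^{-1/2}\|E\|_F$. Hence $\|Z-M\|_F\le3p^{-1/2}\|E\|_F$.

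Since $\|X'-Z\|_F\le\|M^{(k)}-Z\|_F$, we have $\|X'-M\|_F\le b_k+2\|Z-M\|_F$. Together with (1), this proves (15). ∎

**Proof of Theorem 1(a).** By (10), the initial pair satisfies $\|X-M\|_F\le n^{-10}\lambda$. Proposition 9 therefore applies until a tangent step is accepted.

Consider a round in which the test in Step 2 passes. We have $\|X-M\|\le5\lambda$, so $e\le n\lambda$ and $\sigma_k\ge n^3\lambda/2$. Lemma 10 gives
$$\|X'-M\|_F\le2\sqrt n\,e\le\sigma_k/n.$$
Thus $X'$ has rank $k$, and (14) applies to $X'$ as well. It yields
$$\|X'-M\|_F\le2\|X'-M\|_\Omega\le n^{-10}\lambda'.$$
If $\lambda'=0$, then $X'=M$. Otherwise an accepted pair $(X',\lambda')$ is a new valid starting point for Proposition 9. Induction proves (a).

**Proof of (b).** The initial threshold is at most $n^{12}\sigma_1$, and each round at least halves it. This gives the first bound.

Now let $\lambda$ denote the threshold just after Step 1. Call a round *critical* if $n^{-20}\le\lambda/\sigma_i\le n^{20}$ for some $i\le r$. There are $O(r\log n)$ critical rounds. Every other round has a *type* $k\in\{1,\dots,r\}$, defined by
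$$n^{20}\sigma_{k+1}<\lambda<n^{-20}\sigma_k.$$

In a round of type $k$, the matrix thresholded in Step 1 is within $\lambda/2$ of $M$. So $X$ has rank exactly $k$, and the test in Step 2 passes. By (14), (15) and $e\le n\lambda$,
$$\lambda'\le n^{15}\max(\sigma_{k+1},\ \lambda^2/\sigma_k).$$
If the first term is the larger, no later round has type $k$. Otherwise the quantity $u=n^{15}\lambda/\sigma_k\le1/2$ is replaced by at most $u^2$.

Since $\lambda\le u\sigma_1$, each type occurs $O(1+\log\log(1/\varepsilon))$ times before $\lambda\le\varepsilon\sigma_1$. This gives the third bound. After $O(\log(n\kappa))$ rounds, every round has type $r$, which gives the second.

**Proof of (c).** By Proposition 9, it suffices to compute $f_\lambda(G)$ to Frobenius accuracy $n^{-10}\lambda$, given that $\sigma_{r+1}(G)\le\lambda/4$. We use subspace iteration, as in [2].

Draw a standard Gaussian matrix $\Gamma\in\mathbb R^{n_2\times r}$. Let $Q$ be an orthonormal basis for the range of $(GG^T)^\ell G\Gamma$, and output $Qf_\lambda(Q^TG)=f_\lambda(QQ^TG)$ in factored form. The matrix $G$ is the sum of a matrix of rank at most $r$ and one supported on $\Omega$. The cost is therefore $O(\ell(|\Omega|r+nr^2))$.

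Let $G=\sum_is_iu_iv_i^T$ be an SVD, and put $\Gamma_1=[v_1\cdots v_r]^T\Gamma$. Standard Gaussian estimates give $\|\Gamma\|\|\Gamma_1^{-1}\|\le(nT)^C$ with probability at least $1-(nT)^{-12}$.

Suppose $s_i>\lambda/2$. The vector $(GG^T)^\ell G\Gamma\Gamma_1^{-1}e_i$ lies in the range of $Q$ and is within $(\lambda/4)^{2\ell+1}(nT)^C$ of $s_i^{2\ell+1}u_i$. Hence
$$s_i\|(I-QQ^T)u_i\|\le\lambda\,4^{-\ell}(nT)^C\le n^{-12}\lambda$$
for a suitable $\ell=O(\log(nT))$.

Write $G=G_1+G_2$, where $G_1$ contains these singular components. Let $P_1$ project onto the column space of $G_1$. Since $P_1G_2=0$, the last display shows that $QQ^TG$ is within $2\sqrt r\,n^{-12}\lambda$, in Frobenius norm, of
$$G'=G_1+(I-P_1)QQ^TG_2.$$
The two summands have orthogonal row spaces and orthogonal column spaces, and the second has norm at most $\lambda/2$. Thus $f_\lambda(G')=f_\lambda(G_1)=f_\lambda(G)$.

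By (2), $f_\lambda$ is $C$-Lipschitz, so the required accuracy holds. A union bound over the $T$ rounds completes the proof. ∎

## 7. Proof of Theorem 2

We first express the noise as a multiple of a random factor. Partition the rows, and separately the columns, into groups with sizes between $1/\nu$ and $4/\nu$. This is possible by (1), and each side has at most $\nu n$ groups.

Let $S$ be a sign matrix that is constant on the resulting blocks. Take its block pattern to be a submatrix of a Hadamard matrix of order at most $2\nu n$. Then $\|S\|\le6\sqrt{n/\nu}$, so $\sigma\|S\|\le\lambda_*$. The dilation of $S/\|S\|$ is a letter, with the normalized group indicators as the columns of $F$.

By symmetry, the variables $\zeta'_{ij}=S_{ij}\zeta_{ij}/\sigma$ satisfy the assumptions of Section 2. After dilation,
$$\Xi:=p^{-1}P_\Omega\zeta=\sigma\,W'\circ S.$$
Let $G_t=M+H(M-X_t)+\Xi$ and $N_t=(G_t-M)/\lambda_t$. The recursion (6) becomes
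$$N_{t+1}=2H(\Psi_t(N_t))+\Xi/\lambda_{t+1}.$$

Accordingly, add $\tau\Xi/\lambda_{t+1}$ to the right side of (8), and consider only scales $\lambda_{t+1}\ge\lambda_*$. The new term has degree one and cost at most $\lambda_*/\lambda_{t+1}\le1$.

In Lemma 6, replace $\theta_u$ by $\max(\theta_u,\lambda_*/\lambda_{u+1})$. The sum of these numbers over the relevant scales is still $O(r)$. In (11), $6x_0$ becomes $7x_0=1/(2A)$, so Lemma 6 still holds.

The proof of Lemma 8 is unchanged. Lemma 7 holds with $\Xi/\lambda_{t+1}$ subtracted inside the norm, and this term cancels in the recursion for $\Delta_t$.

It remains to check the start of the induction in Proposition 9. Since $\mathbb E\|\Xi\|_F^2\le n^3\sigma^2$, we have $\|\Xi\|_F\le n^8\sigma$ with probability at least $1-n^{-13}$. The choice of the initial threshold then gives $\|\Delta_s\|_F\le n^{-9}$. The rest of that proof yields $\operatorname{rank}X\le r$ and $\|X-M\|\le5\lambda_*$. ∎
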